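\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\G}{\Gamma}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sub}{\subseteq}
\newcommand{\bs}{\backslash}
\newcommand{\Iw}[2]{#1\llbracket #2\rrbracket}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
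\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}

\title[Calegari--Emerton for non-Hermitian groups]{Shimura subvarieties and the Calegari--Emerton conjectures for non-Hermitian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a part of the Calegari--Emerton vanishing conjecture for groups which have no Shimura variety. For the orthogonal groups $\SO(a,b)$ with $a\geq b\geq 3$ and the quaternionic unitary groups $\Sp(a,b)$ with $a\geq b\geq 1$, completed cohomology vanishes in the top $a$ degrees, integrally, for every prime and every tame level. This is about two thirds of the predicted range for $\SO(a,3)$, and half of it for the rank one groups $\Sp(a,1)$. We deduce power-saving bounds for mod $p$ Betti numbers far beyond the real rank. The proof passes the homology of the locally symmetric space through a complex of Shimura subvarieties.
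\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Completed cohomology is defined for every reductive group over $\Q$, and its conjectured properties do not depend on the group having a Shimura variety. The known proofs of these properties do depend on it, since they take place on perfectoid covers. This paper shows that the results for Shimura varieties can nevertheless be carried over, in a range of degrees, to locally symmetric spaces with no complex structure.

Fix a prime $p$ and a connected semisimple group $G/\Q$. Let $K_\infty\sub G(\R)$ be a maximal compact subgroup, and put $X=G(\R)/K_\infty$ and $D=\dim X$. For a compact open $K\sub G(\A_f)$, put $X_K=G(\Q)^+\bs (X\times G(\A_f))/K$. Completed cohomology and homology of tame level $K^p$ are
\[
\tH^j=\varprojlim_r\varinjlim_{K_p}H^j(X_{K^pK_p},\Z/p^r),\qquad
\tH_j=\varprojlim_{K_p}H_j(X_{K^pK_p},\Zp).
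\]
There are compactly supported and Borel--Moore versions $\tH^j_c$ and $\tH_j^{BM}$, and versions with $\Fp$-coefficients. The homology groups are finitely generated over the Iwasawa algebra of $K_p$, so they have a codimension. Put $l_0=\rank G(\R)-\rank K_\infty$ and $q_0=(D-l_0)/2$.

\begin{conj}[Calegari--Emerton \cite{CE12}]\label{conj}\
\begin{enumerate}
\item $\tH^j=\tH^j_c=0$ for $j>q_0$.
\item $\tH_j=\tH_j^{BM}=0$ for $j>q_0$, and both are $p$-torsion-free for $j=q_0$.
\item $\tH_i$ and $\tH_i^{BM}$ have codimension $>q_0+l_0-i$ for $i<q_0$.
\item $\tH_{q_0}$ and $\tH_{q_0}^{BM}$ have codimension $l_0$.
\end{enumerate}
\end{conj}

Thus completed cohomology should vanish in the top $q_0+l_0$ degrees.

\subsection{Main results}
The earlier work divides according to whether $X$ is Hermitian.
\begin{itemize}
\item For Shimura varieties, Scholze \cite{Sc} proved the vanishing of $\tH^j_c$ in the Hodge type case. Hansen and Johansson \cite{HJ} proved the conjecture for pre-abelian type, with $\geq$ in place of $>$ in (3). For general Shimura varieties, vanishing above the middle degree is due to Rodr\'iguez Camargo \cite{RC} after inverting $p$ and to He \cite{He} integrally. Lan and Pan \cite{LP,Pa} have studied the lower degrees.
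\item For arbitrary $G$, Calegari and Emerton \cite{CE09} computed the rank of completed homology over $\Iw{\Zp}{K_p}$ by archimedean methods. This does not control $p$-torsion, or codimension beyond the first.
\item With $\Fp$-coefficients and $X$ not Hermitian, the results known to us come from commuting subgroups or flats, and concern degrees below the real rank. They include stability for $\mathrm{SL}_n$ \cite{CE16}, sublinear growth below the rank for non-uniform lattices \cite{ABFG}, and sublinear growth in degree one for all higher rank lattices \cite{FMW,Sl}.
\end{itemize}

We consider two families of groups, and attach an integer $m$ to each group. Let $F$ be a totally real field.
\begin{itemize}
\item[(O)] $V$ is a nondegenerate quadratic space of dimension $n$ over $F$, and $G=\Res_{F/\Q}\SO(V)$. Let $b$ be the largest Witt index of $V$ at a real place. We assume $b\geq 2$ and put $m=n-\max(b,3)$.
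\item[(Sp)] $V$ is a nondegenerate Hermitian space over a quaternion $F$-algebra with its canonical involution, $\Sp(V)$ is its isometry group, and $G=\Res_{F/\Q}\Sp(V)$. We assume that at some real place the group is $\Sp(a,b)$ with $a\geq b\geq1$, and put $m=a$.
\end{itemize}
In particular $m=a$ if $G(\R)$ is $\SO(a,b)$ times a compact group, with $a\geq b\geq 3$.

\begin{theo}\label{main}
Let $G$ be of type \emph{(O)} or \emph{(Sp)}. For every prime $p$ and every tame level, and with either $\Zp$- or $\Fp$-coefficients, the following hold.
\begin{enumerate}
\item $\tH^j=\tH^j_c=0$ for $j>D-m$.
\item $\tH_j=\tH_j^{BM}=0$ for $j>D-m$. With $\Zp$-coefficients, both are $p$-torsion-free for $j=D-m$.
\item $\tH_i$ and $\tH_i^{BM}$ have codimension $\geq m-i$ for all $i$.
\end{enumerate}
\end{theo}

The following table compares this with the conjecture.
\[
\begin{array}{c|c|c|c|c}
G(\R) & \text{real rank} & D & \text{vanishing proved for} & \text{conjectured for}\\ \hline
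\Sp(a,1) & 1 & 4a & j>3a & j>2a\\
\SO(a,3) & 3 & 3a & j>2a & j>\lfloor 3a/2\rfloor\\
\SO(a,4) & 4 & 4a & j>3a & j>2a
\end{array}
\]

For orthogonal groups the codimension bound improves in low degrees.

\begin{theo}\label{codim}
Let $G$ be of type \emph{(O)} and let $i<m$. With either coefficients, $\tH_i$ has codimension at least
\[
\frac{n(m-i)}{2(n-m+i)}.
\]
If $G(\R)$ is $\SO(a,b)$ times a compact group, with $a\geq b\geq3$, then Conjecture \ref{conj}(3) holds for $\tH_i$ whenever $i\leq \frac{n}{b+1}-b$.
\end{theo}

Let $c_i=m-i$ in case (Sp). In case (O), let $c_i$ be the larger of $m-i$ and the bound in Theorem \ref{codim}.

\begin{coro}\label{growth}
Let $G$ be of type \emph{(O)} or \emph{(Sp)}, and let $\G$ be an arithmetic subgroup contained in a uniform open subgroup $K\sub G(\Qp)$. Put $\G_k=\G\cap K^{p^k}$. Then for $i<m$,
\[
\dim H_i(\G_k,\Fp)=O\big(p^{k(\dim G-c_i)}\big).
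\]
\end{coro}

The index of $\G_k$ is of order $p^{k\dim G}$, so this is a power saving. For the quaternionic hyperbolic lattices in $\Sp(a,1)$, we know of no earlier proof of sublinear growth mod $p$ in these towers, even in degree one.

We stress that we do not prove the whole of Conjecture \ref{conj} for any non-Hermitian group. The method stops short of the middle degree, and it says nothing about $\SO(a,1)$, whose Shimura subvarieties are at most curves.

\subsection{The method}
The proof has two steps.

\smallskip
\textbf{Step One.} By Poincar\'e duality, vanishing in the top $m$ degrees amounts to $H_i(\G,\cC)=0$ for $i<m$, where $\cC$ is the module of continuous $\Fp$-valued functions on $K_p$. We triangulate $\G\bs G(\R)^+$ finely and show that this holds if the simplices of a skeleton can be labelled, monotonically, by subgroups of $\G$ which have the same property in suitable ranges.

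\smallskip
\textbf{Step Two.} We construct such labellings. A vertex of the triangulation is a real frame of $V$. We attach to it a rational vector whose coordinates in that frame are close to prescribed ones. If the mesh is small, the vectors on any simplex then span a subspace of prescribed signature. In case (O) we label the simplex by the pointwise stabilizer of this subspace. This lowers the index, and by induction we reach the Hermitian groups $\SO(a',2)$. In case (Sp) pointwise stabilizers are never of use, since they are again quaternionic. Instead we subdivide once more, so that the Gram matrix of each simplex has entries in a CM field. A $k$-simplex is then labelled by a form of $\SU(k,1)$. In both cases the input is the vanishing theorem of \cite{HJ}.

\smallskip
Deducing vanishing from a group action with acyclic stabilizers is a classical idea, and \cite{ABFG} uses it for homology growth, with parabolic stabilizers. The complexes in case (O) are relatives of the Stiefel complexes of \cite{Vo}. The use of fine triangulations is in the spirit of \cite{Th}. With complex coefficients, the relation between a locally symmetric space and its geodesic subspaces has been studied by spectral methods, for instance in \cite{BC}.

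Section \ref{prelim} translates the conjecture into group homology. Section \ref{criterion} carries out Step One. Sections \ref{orth} and \ref{quat} carry out Step Two and prove Theorem \ref{main}. Section \ref{sec:codim} proves Theorem \ref{codim} and Corollary \ref{growth}.

\section{Preliminaries}\label{prelim}

\subsection{Acyclicity}
For a second countable profinite group $L$, let $\cC(L)$ be the space of continuous functions $L\to\Fp$, with $L$ acting by right translation.

\begin{defi}
A connected semisimple group $G/\Q$ is \emph{$m$-acyclic} if $H_i(\G,\cC(K))=0$ for all $i<m$, all arithmetic subgroups $\G\sub G(\Q)$, and all compact open subgroups $K\sub G(\Qp)$ containing $\G$.
\end{defi}

Let $R$ be an $\Fp$-algebra. A \emph{localizing class} is a class $\cS$ of right $R$-modules closed under subquotients, extensions and direct sums. When we speak of a $\G$-module $M$ in connection with $\cS$, we assume that $M$ has a commuting right action of $R$. Before \S\ref{sec:codim} we only need $R=\Fp$ and $\cS=\{0\}$.

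\begin{lemm}\label{easy}\
\begin{enumerate}
\item Let $\G'\sub\G$ be a normal subgroup. If $H_i(\G',M)\in\cS$ for $i<m$, then $H_i(\G,M)\in\cS$ for $i<m$. In particular, $m$-acyclicity may be checked on neat subgroups of $G(\R)^+$.
\item Let $H\sub G$ be an $m$-acyclic subgroup, and let $\G\sub K$ be as in the definition. Then $H_i(\G\cap H(\Q),\cC(K))=0$ for $i<m$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) follows from the Hochschild--Serre spectral sequence. For (2), put $K_H=K\cap H(\Qp)$. A continuous section of $K\to K/K_H$ identifies $\cC(K)$, as a $K_H$-module, with a direct sum of copies of $\cC(K_H)$.
\end{proof}

If $\G\sub G(\R)^+$ is neat, then $\G\bs X$ is an oriented aspherical manifold, and so
\begin{equation}\label{PD}
H_i(\G,\cC(K))\cong H_c^{D-i}(\G\bs X,\cC(K)).
\end{equation}
The following is our only input from $p$-adic geometry.

\begin{theo}[Hansen--Johansson]\label{HJ}
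If $G$ admits a connected Shimura datum of pre-abelian type, then $G$ is $d$-acyclic, where $d=\dim_{\mathbb C}X$.
\end{theo}

\begin{proof}
Let $\G\sub G(\R)^+$ be neat and arithmetic. By \cite[Theorem 4.4]{HJ}, we have $\varinjlim_{K'}H^j_c((\G\cap K')\bs X,\Fp)=0$ for $j>d$, where $K'$ runs over the compact open subgroups of $G(\Qp)$. By \cite[Proposition 2.9 and Lemma 2.10]{HJ}, this says that $H^j_c(\G\bs X,\cC(K))=0$ for $j>d$. Now use \eqref{PD}, with $D=2d$.
\end{proof}

We apply this to two kinds of groups, both of abelian type by \cite[\S2.3]{De}.
\begin{itemize}
\item $\Res_{F/\Q}\SO(W)$, where $\dim W\geq3$, each real signature of $W$ is $(\dim W,0)$ or $(\dim W-2,2)$, and the second occurs. Here $d\geq \dim W-2$.
\item $\Res_{F/\Q}\SU(W)$, where $W$ is Hermitian over a CM quadratic extension of $F$ and has signature $(k,1)$ at some real place, with $k\geq1$. The other signatures are arbitrary. Here $d\geq k$.
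\end{itemize}

\subsection{Consequences for completed cohomology}

\begin{prop}\label{conseq}
Let $G$ be $m$-acyclic. Let $\G\sub G(\R)^+$ be a neat arithmetic subgroup, let $K\supseteq\G$ be compact open in $G(\Qp)$, and let $\Lambda$ be $\Iw{\Zp}{K}$ or $\Iw{\Fp}{K}$.
\begin{enumerate}
\item $H_i(\G,\Lambda)$ has codimension $\geq m-i$.
\item Suppose that the unipotent radical of every proper parabolic $\Q$-subgroup of $G$ has dimension $\geq m-1$. Then all the conclusions of Theorem \ref{main} hold for $G$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{PD}, $H_c^j(\G\bs X,\cC(K))=0$ for $j>D-m$. Its Pontryagin dual is $H^{BM}_j(\G\bs X,\Iw{\Fp}{K})$. By Nakayama's lemma and the long exact sequence for multiplication by $p$, the module $H^{BM}_j(\G\bs X,\Iw{\Zp}{K})$ vanishes for $j>D-m$ and is $p$-torsion-free for $j=D-m$. Consider the duality spectral sequence \cite[\S1.3]{CE12}
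\[
\Ext^s_\Lambda\big(H_j^{BM}(\G\bs X,\Lambda),\Lambda\big)\Longrightarrow H_{D-s-j}(\G\bs X,\Lambda).
\]
Only terms with $s\geq m-i$ contribute in degree $i$. As $\Lambda$ is Auslander--Gorenstein, each $\Ext^s$ has codimension $\geq s$. This proves (1).

For (2), stratify the Borel--Serre compactification \cite{BS} of $\G\bs X$ by classes of parabolic subgroups. The stratum of a proper parabolic with unipotent radical $N$ is a bundle of compact nilmanifolds $(\G\cap N(\Q))\bs N(\R)$ over a manifold of dimension at most $D-1-\dim N\leq D-m$. The fibres have no higher cohomology with coefficients in $\cC(K)$, by \cite[Proposition 2.15]{HJ}. So no stratum has compactly supported cohomology above degree $D-m$. By excision, $H^j(\G\bs X,\cC(K))=0$ for $j>D-m$. We may therefore repeat the first paragraph with ordinary and Borel--Moore homology exchanged.

Finally take $K_p$ neat. Each completed homology group, and each completed cohomology group mod $p$, is a finite direct sum of the groups just considered, indexed by the components of $X_{K^pK_p}$; see \cite[\S3.2]{HJ}. Vanishing of cohomology with $\Fp$-coefficients gives vanishing with $\Z/p^r$-coefficients by induction on $r$, and hence with $\Zp$-coefficients.
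\end{proof}

\section{Complexes of subgroups}\label{criterion}

\subsection{A factorization}
Let a group $\G$ act on a set $P$. A family of subgroups $(\Delta_\sigma)_{\sigma\in P}$ of $\G$ is \emph{equivariant} if $\Delta_{\gamma\sigma}=\gamma\Delta_\sigma\gamma^{-1}$. If $P$ is a poset, we write $|P|$ for its realization. We use $\overline H$ for reduced homology with $\Fp$-coefficients, so that $\overline H_{-1}(\emptyset)=\Fp$.

\begin{lemm}\label{factor}
Let $P$ be a poset of finite height with a free action of $\G$. Let $(\Delta_\sigma)$ be an equivariant family with $\Delta_\sigma\sub\Delta_\rho$ for $\sigma\leq\rho$. Suppose that
\[
\overline H_{s-1}(|P_{>\sigma}|)\otimes H_t(\Delta_\sigma,M)\in\cS
\]
for all $\sigma$ and all $s,t$ with $s+t=i$. Then the image of $H_i(\G\bs|P|,M)\to H_i(\G,M)$ lies in $\cS$.
\end{lemm}

\begin{proof}
Let $Q$ be the tensor product of $M$ with a free resolution of $\Fp$ over $\Fp[\G]$, with the diagonal action. For each subgroup $\Delta$, the complex of coinvariants $Q_\Delta$ computes $H_\ast(\Delta,M)$. Let $T$ be the total complex of
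\[
\cdots\to\bigoplus_{\sigma_0<\sigma_1<\sigma_2}Q_{\Delta_{\sigma_0}}\to\bigoplus_{\sigma_0<\sigma_1}Q_{\Delta_{\sigma_0}}\to\bigoplus_{\sigma_0}Q_{\Delta_{\sigma_0}}.
\]
The differential is the alternating sum of the face maps, and the face omitting $\sigma_0$ uses the projection $Q_{\Delta_{\sigma_0}}\to Q_{\Delta_{\sigma_1}}$. By equivariance, $\G$ acts on $T$. The projections $Q\to Q_{\Delta_\sigma}\to Q_\G$ and the augmentation give chain maps
\[
(C_\ast(|P|)\otimes Q)_\G\longrightarrow T_\G\longrightarrow Q_\G,
\]
whose composite induces the map in the statement. So it suffices to show that $H_i(T_\G)\in\cS$.

Filter $T$ by the height of $\sigma_0$. The filtration is finite and is split as a filtration of graded $\G$-modules. The face omitting $\sigma_0$ vanishes on the associated graded complex. Since $\G$ acts freely on $P$, the associated graded complex of $T_\G$ is a direct sum over representatives $\sigma$ of $\G\bs P$. The summand for $\sigma$ is the tensor product of $Q_{\Delta_\sigma}$ with the augmented chain complex of $|P_{>\sigma}|$, shifted up by one. Its homology in degree $i$ lies in $\cS$ by assumption.
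\end{proof}

\subsection{Frame complexes}
Let $\G\sub G(\R)^+$ be a neat arithmetic subgroup, and fix a left-invariant Riemannian metric on $G(\R)^+$. Let $\delta>0$ and $0\leq r\leq\dim G$. Choose a combinatorial triangulation of the manifold $\G\bs G(\R)^+$ whose lift to $G(\R)^+$ has simplices of diameter $<\delta$. Let $Z$ be the barycentric subdivision of the $r$-skeleton of the lift. We call $Z$ a \emph{frame complex} of dimension $r$ and mesh $\delta$. It has the following properties.
\begin{itemize}
\item Its vertices are elements of $G(\R)^+$. If $v$ and $v'$ are adjacent, then $v^{-1}v'$ is within $\delta$ of the identity.
\item $\G$ acts freely on its simplices.
\item Each vertex $v$ has a \emph{colour} $c(v)\in\{0,\dots,r\}$, namely the dimension of the simplex of which it is the barycentre. Colours are $\G$-invariant, and adjacent vertices have different colours.
\end{itemize}

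\begin{prop}\label{crit}
Let $Z'$ be a $\G$-invariant subdivision of a frame complex of dimension $r$. Let $(\Delta_\sigma)$ be an equivariant family indexed by the nonempty simplices of $Z'$. Assume one of the following.
\begin{enumerate}
\item[(a)] $r=m-1$, we have $\Delta_\sigma\supseteq\Delta_\rho$ for $\sigma\sub\rho$, and $H_t(\Delta_\sigma,M)\in\cS$ for $t<m-\dim\sigma$.
\item[(b)] $r=m$, we have $\Delta_\sigma\sub\Delta_\rho$ for $\sigma\sub\rho$, and $H_t(\Delta_\sigma,M)\in\cS$ for $t<\dim\sigma$.
\end{enumerate}
Then $H_i(\G,M)\in\cS$ for all $i<m$.
\end{prop}

\begin{proof}
In case (a), order the simplices by reverse inclusion. Then $|P_{>\sigma}|$ is a sphere of dimension $\dim\sigma-1$.

In case (b), order them by inclusion, so that $|P_{>\sigma}|$ is the link of $\sigma$. Links in the $m$-skeleton of a combinatorial manifold are skeleta of spheres. Hence the local homology of $|Z'|$ at every point is concentrated in degree $m$. It follows that the link of $\sigma$ in $Z'$ has reduced homology only in degree $m-\dim\sigma-1$.

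In both cases Lemma \ref{factor} shows that $H_i(\G\bs Z',M)\to H_i(\G,M)$ has image in $\cS$ for $i<m$. Since $i\leq r$, this is also the image of the edge map
\[
H_i(\G\bs G(\R)^+,M)\to H_i(\G,M)
\]
for the principal $K_\infty^+$-bundle $\G\bs G(\R)^+\to\G\bs X$. The spectral sequence of this bundle has $E^2_{st}=H_s(\G,M)\otimes H_t(K_\infty^+,\Fp)$. So the cokernel of the edge map is filtered by subquotients of terms with $s<i$, and we conclude by induction on $i$.
\end{proof}

\section{Orthogonal groups}\label{orth}

Let $V$ be a nondegenerate quadratic space of dimension $n$ over $F$, with signature $(n-b_\tau,b_\tau)$ at the real place $\tau$. Write $V_\tau$ for its completion and $G_V=\Res_{F/\Q}\SO(V)$. For a nondegenerate subspace $W\sub V$, we embed $G_W$ in $G_V$ by letting it act trivially on $W^\perp$.

\subsection{Labelling by vectors}

\begin{lemm}\label{vectors}
Let $r\geq0$ satisfy $r+1\leq n-b_\tau$ for all $\tau$. For each $\tau$, choose $\epsilon_\tau\in\{0,1\}$ with $\epsilon_\tau\leq b_\tau$. Let $\G\sub G_V(\R)^+$ be neat and arithmetic, and let $U_0,\dots,U_r\sub V\otimes_\Q\Qp$ be nonempty $\G$-stable open sets.

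If $Z$ is a frame complex of dimension $r$ and small enough mesh, there is a $\G$-equivariant map $z$ from the vertices of $Z$ to $V$ with the following properties.
\begin{enumerate}
\item $z(v)\in U_{c(v)}$ for every vertex $v$.
\item For every $s$-simplex $\sigma$, the vectors $z(v)$ with $v\in\sigma$ span a nondegenerate subspace of signature $(s+1-\epsilon_\tau,\epsilon_\tau)$ at each $\tau$.
\end{enumerate}
\end{lemm}

\begin{proof}
In $V_\tau$, choose a subspace of signature $(r+1-\epsilon_\tau,\epsilon_\tau)$ and a basis $x_{0,\tau},\dots,x_{r,\tau}$ of it. If $\epsilon_\tau=1$, take a basis of negative vectors. Then any $s+1$ of these vectors span a subspace of signature $(s+1-\epsilon_\tau,\epsilon_\tau)$, because the complement of a negative vector in a Lorentzian space is positive definite. Put $x_c=(x_{c,\tau})_\tau\in V\otimes_\Q\R$.

Let $\delta$ be the mesh. For one vertex $v$ in each $\G$-orbit, use weak approximation to choose $z(v)\in V\cap U_{c(v)}$ with $v^{-1}z(v)$ within $\delta$ of $x_{c(v)}$, for a fixed norm. Extend $z$ equivariantly. The same conditions then hold at every vertex. If $v$ and $v'$ lie in a common simplex, then
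\[
v^{-1}z(v')=(v^{-1}v')\,v'^{-1}z(v')=x_{c(v')}+O(\delta),
\]
uniformly in $v$ and $v'$. So the Gram matrix of the vectors on a simplex is within $O(\delta)$ of the Gram matrix of the corresponding $x_c$, which are distinct. For small $\delta$ the two have the same signatures.
\end{proof}

\subsection{Reduction to index two}
Let $k\geq0$. Say that $V$ has \emph{type $k$} if $b_\tau\leq k+2$ for all $\tau$, if $b_\tau\geq2$ for some $\tau$, and if, in case $k=0$, no $b_\tau$ equals $1$.

\begin{theo}\label{orthmain}
If $n\geq3$ and $V$ has type $k$, then $G_V$ is $(n-k-2)$-acyclic.
\end{theo}

\begin{proof}
We argue by induction on $k$. The case $k=0$ is Theorem \ref{HJ}. Let $k\geq1$ and put $m=n-k-2$. We may assume that $m\geq1$, and by Lemma \ref{easy}(1) that $\G\sub G_V(\R)^+$ is neat.

Put $\epsilon_\tau=0$ if $b_\tau\in\{0,2\}$, and $\epsilon_\tau=1$ otherwise. Since $n-b_\tau\geq m$, Lemma \ref{vectors} applies with $r=m-1$ and $U_c=V\otimes_\Q\Qp$. For an $s$-simplex $\sigma$, let $V_\sigma$ be the orthogonal complement of the vectors on $\sigma$, and put $\Delta_\sigma=\G\cap G_{V_\sigma}(\Q)$. This family is equivariant, and it decreases as $\sigma$ grows.

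The space $V_\sigma$ has dimension $n-s-1\geq k+2\geq3$, and it has $b_\tau-\epsilon_\tau$ negative squares at $\tau$. These numbers are at most $k+1$, none of them is $1$, and one of them is at least $2$. So $V_\sigma$ has type $k-1$. By induction and Lemma \ref{easy}(2), we have $H_t(\Delta_\sigma,\cC(K))=0$ for
\[
t<(n-s-1)-(k-1)-2=m-s.
\]
Proposition \ref{crit}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case \emph{(O)}]
Scale the form by an element of $F^\times$ so that each $b_\tau$ is the Witt index at $\tau$. Then $V$ has type $\max(b,3)-2$, so $G$ is $m$-acyclic.

Every proper parabolic subgroup of $\SO(V)$ stabilizes a totally isotropic subspace of some dimension $l$, with $1\leq l\leq n/2$. So its unipotent radical has dimension at least $l(n-2l)+\binom l2$. This is concave in $l$, and is at least $n-3\geq m$ for $l=1$ and for $l=\lfloor n/2\rfloor$. Hence Proposition \ref{conseq}(2) applies.
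\end{proof}

\section{Quaternionic unitary groups}\label{quat}

Let $B$ be a quaternion algebra over $F$. Let $V$ be a right $B$-module of rank $n$ with a nondegenerate Hermitian form $h$, so that $h(u\alpha,u'\beta)=\bar\alpha h(u,u')\beta$. Fix a real place $\tau$ at which $B$ is ramified and $h$ has signature $(a,b)$, with $a\geq b\geq1$. In this section, signs, signatures and distances always refer to $\tau$. Put $G=\Res_{F/\Q}\Sp(V)$.

\subsection{Unitary subgroups}
Choose a totally imaginary quadratic extension $E/F$ which is nonsplit at all places where $B$ ramifies. Then $E$ embeds in $B$, and $B=E\oplus jE$ with $\bar\alpha j=j\alpha$ for $\alpha\in E$. Write $h=h_1+j\omega$, where $h_1$ and $\omega$ take values in $E$. The form $\omega$ is $E$-bilinear. It is alternating because $h(u,u)\in F$. It is nondegenerate because $h(u,u')=1$ implies $\omega(u,u'j)=1$. So $(V,\omega)$ is a symplectic space over $E$, and $G(\Q)$ preserves $\omega$. The words \emph{isotropic} and \emph{Lagrangian} will refer to $\omega$.

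Let $W\sub V$ be an isotropic $E$-subspace on which $h$ is nondegenerate. Then $h|_W$ is an $E$-valued Hermitian form, and $W\otimes_EB$ embeds in $V$ as a nondegenerate submodule. Letting $\SU(W)$ act on this submodule by extension of scalars, and trivially on its $h$-orthogonal complement, we get $\SU(W)\sub\Sp(V)$. If $W\sub W'$ are two such subspaces, then $\SU(W)\sub\SU(W')$.

We want to label the vertices of a frame complex so that every simplex spans such a subspace. Isotropy is a closed condition, and a vertex may have too many neighbours for it to be imposed directly. We first subdivide, so that each vertex only has to satisfy a few linear equations.

\subsection{A subdivision}
Let $Z$ be a simplicial complex whose vertices are coloured by $\{0,\dots,a\}$, with adjacent vertices of different colours. Let $Z_c$ be the full subcomplex on the colours $\leq c$, with $Z_{-1}$ empty. We define subdivisions $Z'_c$ of $Z_c$ inductively.

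The complex $Z_c$ is the union of $Z_{c-1}$ and the cones $v\ast L_v$, where $v$ has colour $c$ and $L_v\sub Z_{c-1}$ is its link in $Z_c$. Let $L'_v\sub Z'_{c-1}$ be the induced subdivision of $L_v$. We give $v\ast L'_v$ its barycentric subdivision relative to $L_v'$. This has a new vertex $[v,\rho]$, the barycentre of $v\ast\rho$, for each simplex $\rho$ of $L'_v$, including $\rho=\emptyset$. The new simplices are
\begin{equation}\label{simplex}
\sigma\cup\{[v,\rho_0],\dots,[v,\rho_l]\},\qquad \sigma\sub\rho_0\subsetneq\dots\subsetneq\rho_l\in L'_v,
\end{equation}
where $\sigma$ may be empty. This defines $Z'_c$, and we put $Z'=Z'_a$.

Let $\Sigma$ be the simplex with vertices $0,\dots,a$, coloured tautologically. Each simplex of $Z$ is subdivided in the same way as the face of $\Sigma$ with the same colours. So the colouring induces a simplicial map $\chi:Z'\to\Sigma'$ which is injective on every simplex.

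\subsection{The model}
We first solve the labelling problem on $\Sigma'$, in a way that survives perturbation.

\begin{lemm}\label{model}
There are isotropic subspaces $Y_0,\dots,Y_a\sub V$, and a vector $y(w)\in Y_c$ for each vertex $w=[c,\rho]$ of $\Sigma'$, with the following properties.
\begin{enumerate}
\item The vectors on any $k$-simplex of $\Sigma'$ span an isotropic subspace of dimension $k+1$, on which $h$ has signature $(k,1)$.
\item For any simplex $\rho$ of $\Sigma'_{c-1}$, the linear forms $\omega(y(w),\cdot)$ with $w\in\rho$ are linearly independent on $Y_c$.
\end{enumerate}
\end{lemm}

\begin{proof}
Replacing $V$ by a submodule, we may assume that it has signature $(a,1)$. Then $\dim_EV=2a+2$. Fix a negative vector $x\in V$. We construct the data by induction on $c$, arranging that
\begin{itemize}
\item $Y_c$ is a Lagrangian containing $x$, and every $y(w)$ is negative;
\item the vectors on any simplex of $\Sigma'_c$ are linearly independent and pairwise $\omega$-orthogonal;
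\item if $c<a$, the span of these vectors does not contain $x$.
\end{itemize}
This will give (1), since the $h$-orthogonal complement of a negative vector in $V$ is positive definite.

Suppose the colours $<c$ have been treated. For a simplex $\rho$ of $\Sigma'_{c-1}$, let $W_\rho$ be the span of its vectors. It is isotropic of dimension $|\rho|\leq c$. Each of its vectors lies in a Lagrangian containing $x$, so $W_\rho$ lies in the $\omega$-orthogonal $x^\perp$. As $x\notin W_\rho$, it injects into the symplectic space $x^\perp/xE$.

For a Lagrangian of $x^\perp/xE$, meeting a given isotropic subspace trivially is a nonempty Zariski open condition. The Lagrangian Grassmannian is irreducible and has Zariski dense $E$-points. So some Lagrangian meets the images of all the $W_\rho$ trivially. Let $Y_c$ be its preimage in $x^\perp$. This is a Lagrangian of $V$ which contains $x$, and $Y_c\cap W_\rho=0$ for all $\rho$. Since $Y_c^\perp=Y_c$, this gives (2). Hence
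\[
Y_c^\rho=\{u\in Y_c:\omega(W_\rho,u)=0\}
\]
has dimension $a+1-|\rho|$. It contains $x$.

Choose the vectors $y([c,\rho])\in Y_c^\rho$ in order of decreasing $|\rho|$. For every chain $\rho\subsetneq\rho_1\subsetneq\dots\subsetneq\rho_l$ with $l\geq0$, we require $y([c,\rho])$ to avoid the span of $y([c,\rho_1]),\dots,y([c,\rho_l])$ and, if $c<a$, of $x$. Since $l\leq c-|\rho|$, this span has dimension at most $a-|\rho|<\dim Y_c^\rho$. The negative vectors form a nonempty open subset of $Y_c^\rho\otimes_{F,\tau}\R$. So we may also take $y([c,\rho])$ negative.

Consider a simplex \eqref{simplex}. Its new vectors, together with $x$ if $c<a$, are linearly independent in $Y_c$, and $Y_c\cap W_\sigma=0$. This gives the required independence. The new vectors are $\omega$-orthogonal to each other because $Y_c$ is isotropic. They are $\omega$-orthogonal to $W_\sigma$ because $\sigma\sub\rho_0$.
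\end{proof}

\subsection{Labelling by isotropic subspaces}

\begin{prop}\label{labels}
Let $\G\sub G(\Q)$ be neat and arithmetic. Let $Z$ be a frame complex of dimension $a$ and small enough mesh $\delta$. Then there is a $\G$-equivariant map $z$ from the vertices of $Z'$ to $V$, such that the vectors on any $k$-simplex $\sigma$ span an isotropic subspace $W_\sigma$ of dimension $k+1$ and signature $(k,1)$.
\end{prop}

\begin{proof}
Note that $G(\R)$ is connected. Fix the data of Lemma \ref{model}. The implied constants below depend only on these data and on the choice of metrics.

The group $G(\Q)$ is dense in $G(\R)$. So for each vertex $v$ of $Z$ we can choose $g_v\in G(\Q)$ within $\delta$ of $v$, with $g_{\gamma v}=\gamma g_v$. Then $g_v^{-1}g_{v'}=1+O(\delta)$ when $v$ and $v'$ are adjacent. We construct $z(w)$ for $w=[v,\rho]$ by induction on $c=c(v)$, so that
\begin{enumerate}
\item[(i)] $z(w)\in g_vY_c$;
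\item[(ii)] $\omega(z(w'),z(w))=0$ for all $w'\in\rho$;
\item[(iii)] $g_v^{-1}z(w)=y(\chi w)+O(\delta)$.
\end{enumerate}
These conditions are $\G$-invariant, so it is enough to treat one $v$ in each orbit.

A vertex $w'=[v',\rho']$ of $\rho$ lies in the interior of a simplex of $L_v$ having $v'$ as a vertex. So $v'$ is adjacent to $v$, and (iii) for $w'$ gives $g_v^{-1}z(w')=y(\chi w')+O(\delta)$. Consider the $E$-linear forms $\omega(g_v^{-1}z(w'),\cdot)$ on $Y_c$, for $w'\in\rho$. They are within $O(\delta)$ of the forms $\omega(y(\chi w'),\cdot)$. By Lemma \ref{model}, the latter are linearly independent and vanish at $y(\chi w)$. Hence, for small $\delta$, the former have a common zero $u\in Y_c$ with $u=y(\chi w)+O(\delta)$. Indeed, fix an $E$-subspace of $Y_c$ on which the model forms are a basis of the dual, and correct $y(\chi w)$ by a vector of this subspace. The estimates are uniform because $\Sigma'$ is finite. Put $z(w)=g_vu$.

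By (i), (ii) and induction on $c$, the vectors on any simplex \eqref{simplex} are pairwise $\omega$-orthogonal. So their Gram matrix for $h$ has entries in $E$. By (iii), it is within $O(\delta)$ of the Gram matrix of the corresponding simplex of $\Sigma'$. For small $\delta$ it is therefore nondegenerate of signature $(k,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case \emph{(Sp)}]
Let $\G$ be neat and arithmetic, and let $K\supseteq\G$ be compact open. With the notation of Proposition \ref{labels}, put $\Delta_\sigma=\G\cap\SU(W_\sigma)(F)$. This family is equivariant, and it increases with $\sigma$. By Theorem \ref{HJ} and Lemma \ref{easy}(2), we have $H_t(\Delta_\sigma,\cC(K))=0$ for $t<\dim\sigma$. Proposition \ref{crit}(b) gives $H_i(\G,\cC(K))=0$ for $i<a$. So $G$ is $a$-acyclic.

The group $\Sp(V)$ is absolutely almost simple of absolute rank $n>a$. The unipotent radical of any proper parabolic subgroup therefore has dimension at least $n$, and Proposition \ref{conseq}(2) applies.
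\end{proof}

\section{Codimension and growth}\label{sec:codim}

So far we have not controlled the $p$-adic position of the labels. We now use this freedom to locate the support of completed homology.

\subsection{Partial torsion}
Let $V$ be as in \S\ref{orth}, and put $V_p=V\otimes_\Q\Qp$ and $\mathcal O_p=\mathcal O_F\otimes\Zp$. Call an orthogonal basis $e=(e_1,\dots,e_n)$ of $V_p$ over $F\otimes\Qp$ \emph{small} if $(e_j,e_j)\in p^2\mathcal O_p$ for all $j$. For such a basis put
\[
T_{jl}(u)=(u,e_j)e_l-(u,e_l)e_j,\qquad \mathfrak L=\bigoplus_{j<l}\mathcal O_pT_{jl},\qquad K(e)=\exp\mathfrak L.
\]
Then $[\mathfrak L,\mathfrak L]\sub p^2\mathfrak L$, and $K(e)$ is a uniform open subgroup of $G_V(\Qp)$. Filter $\Omega=\Iw{\Fp}{K(e)}$ by powers of its maximal ideal. The graded ring is the polynomial ring $S=\mathrm{Sym}_{\Fp}(\mathfrak L/p\mathfrak L)$ \cite[Theorem 7.24]{DDMS}, and conjugation by $K(e)$ acts trivially on it.

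Let $N$ be a finitely generated $\Omega$-module with a good filtration. The support of $\gr N$ in $\operatorname{Spec}S$ is independent of the filtration. In a short exact sequence, the support of the middle term is the union of the other two. The codimension of the support is the codimension of $N$. See \cite[\S5]{AB} for these facts.

For $I\sub\{1,\dots,n\}$, let $S_I\sub S$ be the subalgebra generated by the images of the $\mathcal O_pT_{jl}$ with $j,l\in I$. Say that $N$ is \emph{$I$-torsion} if a nonzero element of $S_I$ kills $\gr N$. Since $S_I$ is a domain and $\Omega$ is Noetherian, the modules whose finitely generated submodules are all $I$-torsion form a localizing class $\cS_I$.

\begin{prop}\label{Itorsion}
Let $V$ have type $k$, let $e$ be a small basis, and let $\G\sub K(e)$ be arithmetic. If $|I|\geq i+k+3$, then $H_i(\G,\Omega)$ is $I$-torsion.
\end{prop}

\begin{proof}
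We use induction on $n$, for all $i$ at once. By Lemma \ref{easy}(1) we may replace $\G$ by any normal subgroup of finite index. So we assume that $\G\sub G_V(\R)^+$ is neat.

If $|I|=n$, then $i<n-k-2$. By Theorem \ref{orthmain} and Proposition \ref{conseq}(1), $H_i(\G,\Omega)$ has positive codimension, as required.

Otherwise, renumber so that $1\notin I$. Choose distinct integers $\lambda_0,\dots,\lambda_i$ divisible by a large power $p^\nu$, and put
\[
u_c=e_1+\lambda_ce_2+\dots+\lambda_c^{\,i}e_{i+1}.
\]
Taking divided differences, we see that the span of any $s+1$ of the $u_c$ has a basis congruent to $e_1,\dots,e_{s+1}$ modulo $p^\nu$. The $K(e)$-orbit of the nondegenerate subspace $\langle e_1,\dots,e_{s+1}\rangle$ is open in the Grassmannian. So for large $\nu$ all these spans lie in this orbit. This remains true when each $u_c$ moves in a small compact open neighbourhood $U_c$. After shrinking $\G$, we may assume that it stabilizes every $U_c$.

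We have $i+1\leq n-k-2\leq n-b_\tau$. Apply Lemma \ref{vectors} with $r=i$, with all $\epsilon_\tau=0$, and with these sets $U_c$. Define $V_\sigma$ and $\Delta_\sigma$ as in the proof of Theorem \ref{orthmain}. Let $\sigma$ be an $s$-simplex. Then $V_\sigma$ has type $k$ and dimension $n-s-1$. For some $g\in K(e)$, the vectors $e'=(ge_{s+2},\dots,ge_n)$ form a small basis of $V_{\sigma,p}$. Moreover
\[
\Delta_\sigma\sub K(e)\cap G_{V_\sigma}(\Qp)=K(e').
\]
Put $\Omega'=\Iw{\Fp}{K(e')}$ and $I'=I\smallsetminus\{2,\dots,s+1\}$. Then $|I'|\geq(i-s)+k+3$. By induction, $N'=H_t(\Delta_\sigma,\Omega')$ is $I'$-torsion for $t\leq i-s$.

Since $\Omega$ is flat over $\Omega'$, we have $H_t(\Delta_\sigma,\Omega)=N'\otimes_{\Omega'}\Omega$. This has a good filtration whose graded module is a quotient of $\gr N'\otimes_{\gr\Omega'}S$. As $g$ acts trivially on $S$, the map $\gr\Omega'\to S$ identifies the subalgebra of $\gr\Omega'$ attached to $I'$ with $S_{I'}\sub S_I$. Therefore $H_t(\Delta_\sigma,\Omega)\in\cS_I$ for $t\leq i-s$. We conclude by Proposition \ref{crit}(a), with $m=i+1$.
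\end{proof}

\begin{proof}[Proof of Theorem \ref{codim}]
After scaling, $V$ has type $k=n-m-2$. Put $r=n-m+i$. We show that $N=H_i(\G,\Iw{\Fp}{K})$ has codimension at least $n(n-r)/2r$, for every arithmetic $\G$ and every compact open $K\supseteq\G$. This bound decreases with $i$, and induction from an open subgroup preserves codimension. So by Lemma \ref{easy}(1) we may assume that $\G\sub K=K(e)$.

Choose variables for the polynomial ring $S$ by taking an $\Fp$-basis of each summand $(\mathcal O_p/p)T_{jl}$. Let $\mathfrak q$ be a prime in the support of $\gr N$, of height $\eta$. Choose a transcendence basis of the fraction field of $S/\mathfrak q$ among the variables. Exactly $\eta$ variables are left out. Form the graph on $\{1,\dots,n\}$ in which $j$ and $l$ are joined if a variable belonging to $T_{jl}$ is left out. It has at most $\eta$ edges.

If $I$ spans no edge, then $S_I\cap\mathfrak q=0$, so $N$ is not $I$-torsion. By Proposition \ref{Itorsion}, this forces $|I|\leq i+k+2=r$. By Tur\'an's theorem, a graph on $n$ vertices with independence number at most $r$ has at least $n(n-r)/2r$ edges. Hence $\eta\geq n(n-r)/2r$.

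This proves the bound with $\Fp$-coefficients. The reduction of $\tH_i$ modulo $p$ embeds in completed homology mod $p$. The codimension of a finitely generated $\Iw{\Zp}{K}$-module is at least that of its reduction over $\Iw{\Fp}{K}$. So the bound also holds with $\Zp$-coefficients.

In the last assertion we have $r=b+i\leq n/(b+1)$. The bound is then at least $nb/2$, which exceeds $\lceil ab/2\rceil=q_0+l_0$.
\end{proof}

\subsection{Betti numbers}
The passage from codimension to growth follows \cite{CE09}. We include the short argument.

\begin{proof}[Proof of Corollary \ref{growth}]
Put $\Omega=\Iw{\Fp}{K}$, $\Omega_k=\Fp[K/K^{p^k}]$ and $N_t=H_t(\G,\Omega)$. For $t\leq i$, the module $N_t$ has codimension at least $c_i$. This follows from Proposition \ref{conseq}(1), Lemma \ref{easy}(1) and the preceding proof. By Shapiro's lemma, $H_i(\G_k,\Fp)$ is a direct summand of $H_i(\G,\Omega_k)$. There is a spectral sequence
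\[
\Tor^\Omega_s(N_t,\Omega_k)\Longrightarrow H_{s+t}(\G,\Omega_k).
\]
Write $\gr\Omega=\Fp[x_1,\dots,x_{\dim G}]$. Then $\gr\Omega_k$ is its quotient by the $x_j^{p^k}$. So $\dim\Tor_s^\Omega(N_t,\Omega_k)$ is at most the total dimension of the Koszul homology of $\gr N_t$ with respect to these elements.

Let $d\leq\dim G-c_i$ be the dimension of $\gr N_t$. After extending scalars and changing variables linearly, we may assume that $\gr N_t$ is finite over the polynomial ring in $x_1,\dots,x_d$. Such a change preserves the span of the $x_j^{p^k}$. The Koszul homology with respect to $x_1^{p^k},\dots,x_d^{p^k}$ has total dimension at most $p^{kd}$ times that with respect to $x_1,\dots,x_d$, which is finite. Each further variable at most doubles the total dimension. This gives the bound $O(p^{kd})$.
\end{proof}

\end{document}
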